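\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newcommand{\ls}{\lesssim}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title[Transformerless realizations]{On the Number of Elements in Transformerless Realizations of Positive Real Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Realizations of rational positive real functions by networks of resistors, inductors and capacitors, without transformers, are studied. The construction of Bott and Duffin uses a number of elements which is exponential in the degree $n$. It is shown that $O(n)$ elements always suffice, and this order is optimal. The network is obtained from a long resolvent representation in the sense of Bessmertny\u{\i}. Its resistive kernel is split into local parts, and its state space is given coordinates in which the coefficients of the pencil are sparse and diagonally dominant.
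\end{abstract}
\maketitle

\section{Introduction}\label{s1}
In 1949 R.~Bott and R.~J.~Duffin \cite{BD} proved that every nonzero \emph{positive real} function, i.e., a real rational function $Y$ with $\operatorname{Re}Y(s)\ge0$ for $\operatorname{Re}s>0$, is the admittance of a two-terminal network of positive resistors, inductors and capacitors (an \emph{RLC network}). The earlier realizations of Brune \cite{Br} and Darlington \cite{Da} have size proportional to the degree of $Y$, but contain transformers. A step of the Bott--Duffin procedure lowers the degree by two and leaves two functions to be realized. Let $\mathcal E(n)$ be the least number of elements that suffices for all positive real functions of degree $n$. Then
\[
2n+1\le\mathcal E(n)=O(2^{n/2}),
\]
the lower bound being a count of parameters. The closest later results are the following:
\begin{itemize}
\item Reza \cite{Re}, Pantell \cite{Pa}, and Fialkow and Gerst \cite{FG} saved one element in each step, but kept the doubling;
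\item Miyata \cite{Mi} and Kuh \cite{Ku} obtained economical networks for special classes of functions by splitting the real part into summands;
\item Hughes and Smith \cite{HS} and Hughes \cite{Hu} proved that, for certain functions of degree two, the classical networks have the least possible number of reactive elements.
\end{itemize}
How many elements are needed in general is an old question of network synthesis (see \cite{Ka,HMS}). As noted in \cite{Hu}, the general algorithms had not been improved since the 1950s, and we know of no published subexponential bound. We determine the order of growth of $\mathcal E(n)$.

\begin{thm}\label{main}
There is an absolute constant $C$ such that every positive real function of degree $n\ge1$ is the admittance of an RLC network with at most $Cn$ elements.
\end{thm}

Our pencils have the form studied by Bessmertny\u{\i} \cite{Bes} and Kalyuzhny\u{\i}-Verbovetzki\u{\i} \cite{KV}. If the three kinds of elements are given independent variables, then $Y(s)=f(1,s,1/s)$, where $f$ is a Schur complement of a linear pencil with positive semidefinite coefficients. By \cite[Theorem~2.7]{KV}, such a representation amounts to a decomposition $f(z)=\sum z_k\Phi_k(z,\zeta)$ with positive semidefinite kernels, and the pencil is rebuilt from factorizations of the kernels. In these terms one can describe two freedoms which a graph hides. The function $Y$ prescribes the resistive kernel $\Phi_1$ only on the diagonal over the imaginary axis, where it equals $\operatorname{Re}Y$. Also, the state space has no preferred basis. We use both freedoms to reach a sparse pencil with diagonally dominant coefficients, and only then return to a graph.

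Several tools are classical: Darlington's realization with surplus factors, the splitting of Miyata, the removal of poles due to Foster and Cauer, and the double cover of a signed graph \cite{Gr}. Section~\ref{s4} uses subspace iteration, as in the QR algorithm \cite{Wa}, and an angle estimate of Davis--Kahan type \cite{DK}.

In Section~\ref{s2} we show how spare capacitance and inductance replace a transformer. In Section~\ref{s3} we describe the operations on the resistive kernel. In Section~\ref{s4} we reduce $Y$ to a chain of weakly coupled blocks of total degree $O(n)$. In Section~\ref{s5} each block is split into a bounded number of pieces, and in Section~\ref{s6} the transformers are removed. Section~\ref{s7} contains a summary and two problems.

We write $\ls$, $\asymp$ and $O(\cdot)$ for estimates with absolute constants, and indicate other dependence by subscripts. Put
\[
f_*(s)=f(-s),\qquad \La_k(s)=s/k+k/s,\qquad d(k,k')=|\log(k/k')|.
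\]
Distances and lengths on $(0,\infty)$ refer to $d$. A \emph{window} is an interval $[h,eh]$ with $h\in e^{\mathbb Z}$. For a scalar or vector function $\varphi$ put
\[
I(\varphi;f)=\frac2\pi\int_0^\infty f(\omega)|\varphi(i\omega)|^2\frac{d\omega}\omega,\qquad I_h(\varphi)=I(\varphi;1_{[h,eh]}).
\]

\section{Pencils, modes and signed networks}\label{s2}
\subsection{}
A \emph{pencil} is an expression $\mathcal G+s\mathcal C+s^{-1}\mathcal L$, where $\mathcal G,\mathcal C,\mathcal L$ are positive semidefinite quadratic forms in finitely many real variables, called \emph{nodes}. One node $u$ is the input. For $s>0$ the minimum over the other nodes is $Y(s)u^2$, and the Schur complement $Y$ is the \emph{admittance}. Two expressions are \emph{equivalent} if they agree for all $s>0$ after minimization over their auxiliary nodes.

A \emph{signed network} of size $N$ is a sum of $N$ terms $cs^j(V\pm V')^2$ or $cs^jV^2$, where $c\ge0$, $j\in\{0,1,-1\}$, and $V,V'$ are nodes. Let $\mathcal N_N$ be the set of admittances of RLC networks with at most $N$ elements.

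\begin{lem}\label{closed}
The admittance of a signed network of size $N$ lies in $\mathcal N_{2N}$. If $Y_j\in\mathcal N_N$ and $Y_j(s)\to Y(s)\in(0,\infty)$ for all $s>0$, then $Y\in\mathcal N_N$.
\end{lem}
\begin{proof}
Take two vertices $V^\pm$ for each node, and a vertex $0$. Replace $(V-V')^2$ by the two edges $V^\pm V'^\pm$, replace $(V+V')^2$ by $V^\pm V'^\mp$, and $V^2$ by $V^\pm0$. With potentials $\pm1$ at the terminals $u^\pm$, the energy has an odd minimizer. Hence the admittance is $Y/2$, and we double all coefficients.

For the second claim, pass to a subsequence with a fixed graph and fixed kinds of elements, along which the coefficients converge in $[0,\infty]$. Delete the edges with limit $0$ and contract those with limit $\infty$. The minima of the energy, taken over potentials in $[0,1]$, converge to the minimum for the resulting network.
\end{proof}

\subsection{}
A \emph{tank} at $V$ is a term $(Cs+\Gamma/s)V^2$ with $C,\Gamma\ge0$. A \emph{mode} of frequency $\nu>0$ is a term $L^2/\La_\nu(s)$, where $L$ is a linear form in the nodes. We have
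\begin{equation}\label{mode}
\frac{(L_1+L_2)^2}{\La_\nu(s)}=\min_x\Big\{\frac\nu s(L_1-x)^2+\frac s\nu(x+L_2)^2\Big\}.
\end{equation}
For $L=\sum c_jV_j$ put $\|L\|=\sum|c_j|$. Then
\begin{equation}\label{def}
L^2+\sum_j|c_j|(\|L\|-2|c_j|)V_j^2=\sum_{i<j}|c_ic_j|\big(V_i+\operatorname{sign}(c_ic_j)V_j\big)^2.
\end{equation}
The added coefficient of $V_j^2$ is the \emph{deficit} of $L^2$ at $V_j$; it may be negative. We say that an expression \emph{costs} $T_j(s)$ at $V_j$ if it becomes equivalent to a signed network when the tanks $T_j(s)V_j^2$ are added. No tank is ever added at $u$.

In the next two lemmas $P=\sum p_jV_j$ and $P_0=\sum p_{0j}V_j$ do not contain $u$, and each has at most three terms. The signed networks obtained have bounded size.

\begin{lem}\label{direct}
If $|\alpha|\ge\|P\|$, the mode $(\alpha u+P)^2/\La_\nu(s)$ costs $|p_j|(|\alpha|+\|P\|-2|p_j|)s/\nu$ at $V_j$. The same holds with $\nu/s$ in place of $s/\nu$.
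\end{lem}
\begin{proof}
Take $L_1=\alpha u$, $L_2=P$ and $x=\alpha\zeta$ in \eqref{mode}, and apply \eqref{def}. The deficit at the new node $\zeta$ is nonpositive. For the second claim interchange $s/\nu$ and $\nu/s$.
\end{proof}

A mode in which the input does not dominate can be joined to one in which it does.

\begin{lem}\label{tail}
Let $|\alpha|\le\|P\|$, $\|P_0\|\le|\alpha_0|/4$, $\varrho=\nu/\nu_0$, and
\begin{equation}\label{demand}
\alpha_0^2\ge16|\alpha|\,\|P\|(1+\varrho^2)\La_{\nu_0}(\nu).
\end{equation}
Put $q_j=|p_j|(|\alpha|+\|P\|-|p_j|)$. Then $(\alpha_0u+P_0)^2/\La_{\nu_0}(s)+(\alpha u+P)^2/\La_\nu(s)$ costs at $V_j$ the amount $2|\alpha_0p_{0j}|s/\nu_0$ plus, at our choice,
\[
\text{either}\quad 2q_j(1+\varrho^2)\frac s\nu\qquad\text{or}\quad 4q_j(1+\varrho^2)\frac\nu s+2q_j\varrho^2\frac s\nu .
\]
The same holds with $s,\nu,\nu_0$ replaced by their reciprocals.
\end{lem}
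\begin{proof}
Let $\alpha_0>0$ and $\gamma=\alpha\varrho/\alpha_0$. (If $\alpha=0$, the first mode is not needed.) Apply \eqref{mode} to both modes, with internal variables $\alpha_0U-\gamma X$ and $\alpha U+X$. This gives
\begin{align*}
\mathcal L&=(\alpha_0^2\nu_0+\alpha^2\nu)(u-U)^2+\nu(1+\alpha^2\varrho/\alpha_0^2)X^2,\\
\mathcal C&=\nu_0^{-1}(\alpha_0U-\gamma X+P_0)^2+\nu^{-1}(\alpha U+X+P)^2 .
\end{align*}
Put $\tau=\|P\|+|\alpha|(1+2\varrho^2)$, and take $X=\tau\zeta$ for the first choice and $X=\tau\zeta-P$ for the second. By \eqref{demand}, $\alpha_0^2\ge8|\alpha|\tau(\varrho+1/\varrho)$. Hence $|\gamma|\tau\le\alpha_0/8$ and $\alpha^2\varrho\le\alpha_0^2$.

At $U$ the two terms of $\mathcal C$ have deficits at most $-\alpha_0^2/(2\nu_0)$ and $2|\alpha|\tau/\nu$. At $\zeta$ they have deficits at most $2|\alpha|\tau\varrho^2/\nu$ and $-2|\alpha|\tau\varrho^2/\nu$. Both sums are nonpositive. The deficit of $\mathcal L$ at $\zeta$ is nonpositive, as $\tau\ge\|P\|$. The deficits at $V_j$, read from \eqref{def}, do not exceed the stated amounts.
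\end{proof}

\section{Splitting of the resistive kernel}\label{s3}
\subsection{}
A \emph{factor} is a fraction $\varphi=N/Q$, not necessarily reduced, with $\varphi(0)=\varphi(\infty)=0$. Here $Q$ is a real polynomial which is \emph{stable}, i.e., has no zeros in $\operatorname{Re}s\ge0$, and $N$ is a column of real polynomials, all even or all odd. The matrix $\varphi\varphi^*$ is real on the imaginary axis. Put
\[
Y_\varphi(s)=\frac2\pi\int_0^\infty\frac{s}{s^2+\omega^2}\,\varphi(i\omega)\varphi(i\omega)^*\,d\omega ,
\]
and let $Y_\varphi[V]$ be its quadratic form. Clearly,
\begin{equation}\label{split}
Y_\varphi=\sum Y_{\varphi\psi_j}\qquad\text{if }\ \sum|\psi_j(i\omega)|^2=1 .
\end{equation}

We recall Darlington's construction. Write $Q=Q_1+Q_2$, where $Q_2$ has the parity of $N$ and $Q_1$ the opposite parity. Put $y=Q_2/Q_1$ and $g=N/Q_1$, so that $\varphi=g/(1+y)$. Since $Q$ is stable, $y$ is odd and positive real, and
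\[
y=y_0+\sum_\nu b_\nu^2/\La_\nu,\qquad g=\sum_\nu b_\nu a_\nu/\La_\nu,
\]
where $y_0=Cs+\Gamma/s$, $b_\nu>0$, and the $a_\nu$ are real columns. The function $\sum a_\nu a_\nu^T/\La_\nu-gg^T/(1+y)$ has no poles in $\operatorname{Re}s\ge0$, vanishes at infinity, and has real part $\varphi\varphi^*$ on the axis. So $Y_\varphi[V]$ is equivalent to the \emph{Darlington pencil}
\begin{equation}\label{darl}
(1+y_0)w^2+\sum_\nu(a_\nu\cdot V+b_\nu w)^2/\La_\nu(s).
\end{equation}
Conversely, every pencil \eqref{darl} with distinct $\nu$ and nonzero $b_\nu$ arises in this way.

Let $\hat\chi$ be a real even rational function without imaginary poles, such that $\hat\chi g$ has only imaginary poles, and let $\chi(\omega)=\hat\chi(i\omega)$. Let $j$ be odd and $s^j\hat\chi gg^T\to0$ at $0$ and $\infty$. Integrate $s^{j-1}\hat\chi gg^T/(1+y)$ along the imaginary axis, indented at the poles. Cauchy's theorem gives
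\begin{equation}\label{mom}
\sum_\nu\chi(\nu)|a_\nu|^2\nu^j=I(\varphi;\omega^j\chi),
\end{equation}
and the same holds for each component of $\varphi$.

\subsection{}
The \emph{band} $[k,k']$ of order $M\ge20$ is the function
\[
\chi(\omega)=\frac1{1+(\omega/k')^{2M}}-\frac1{1+(\omega/k)^{2M}} .
\]
Bands on adjacent intervals add up. Let $B$ be the stable (Butterworth) polynomial with $|B(i\omega)|^2=1+\omega^{2M}$. Then $\chi=|\psi(i\omega)|^2$, where $\psi=cs^M/(B(s/k)B(s/k'))$. Put $W=Y_\psi$ and $\hat\chi=\psi\psi_*=(W+W_*)/2$.

Suppose that \emph{cuts} $k_0<\dots<k_m$ are given, and let $F=\prod B(s/k_c)$. We \emph{pad} a factor by passing to $NFF_*/(QF^2)$, which does not change $Y_\varphi$. The \emph{share} of a band between two cuts is
\[
\sum_\nu\chi(\nu)(a_\nu\cdot V+b_\nu w)^2/\La_\nu(s)=\mathbf y^\chi[V]+2w\,g^\chi\cdot V+y^\chi w^2 ,
\]
where $a_\nu,b_\nu$ belong to the padded factor. So do $\varphi,g,y$ in the next two lemmas.

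\begin{lem}\label{share}
We have $g^\chi=\hat\chi g$ and $y^\chi=W+\hat\chi(y-1)$. For odd $|j|\le M$, formula \eqref{mom} holds, and
\[
\sum\chi(\nu)b_\nu a_\nu\nu^j=0,\qquad \sum\chi(\nu)b_\nu^2\nu^j=I(1;\omega^j\chi).
\]
Let $k_0\to0$ and $k_m\to\infty$, the other cuts being fixed. Then, for the band $[k_0,k_m]$ and each $s>0$, we have $W(s)\to1$, and $w^2$ plus the share differs from \eqref{darl} by $o(1)$, the coefficients staying bounded.
\end{lem}
\begin{proof}
At the zeros of $F$ and $F_*$ we have $g=0$, and $y=-1$ and $y=1$ respectively. So $\hat\chi g$ and $\frac12W(y+1)+\frac12W_*(y-1)$ have only the poles $\pm i\nu$, with the required residues. Both vanish at infinity, and this proves the two formulas. Their expansions at $0$ and $\infty$ give the moments.

For fixed $s>0$ we have $|(1-y)/(1+y)|\le|Q_*/Q|<1$, with the unpadded $Q$. So all coefficients stay bounded. Finally, $\hat\chi(s)\to1$, $W(s)\to1$, and $\sum(1-\chi(\nu))|a_\nu|^2\nu\to0$ by \eqref{mom}.
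\end{proof}

A band is \emph{wide} if $k'\ge ek$, and \emph{narrow} if $k'=e^{1/M}k$. The next lemma produces a tank.

\begin{lem}\label{extract}
The share of a wide or narrow band is equivalent to
\begin{equation}\label{ext}
(w-v)^2/Z(s)+T(s)v^2+\sum_\nu(a'_\nu\cdot V+\beta_\nu v)^2/\La_\nu(s),
\end{equation}
with a new node $v$ and no more modes than before. Both $Z$ and $T$ are positive multiples of $k/s+s/k'$, and:
\begin{enumerate}
\item[(i)] for a wide band both multiples are $\asymp1$, and for a narrow band they are $\asymp M$; in both cases $\sum\beta_\nu^2T(\nu)\ls1$;
\item[(ii)] $\sum|a_\nu'|^2\nu^j=I(\varphi;\omega^j\chi)$ for odd $|j|\le M$, and the same holds for each component;
\item[(iii)] $a'_\nu/\beta_\nu$ is the value of $\varphi\,(1+ZW_*)$ at $i\nu$. In particular, this value is real.
\end{enumerate}
\end{lem}
\begin{proof}
Let $Z$ be the sum of the polar parts of $1/y^\chi$ at $0$ and $\infty$. Put $y_1=1/(1/y^\chi-Z)$, and let $T$ be the sum of its polar parts there. As $y_1$ is odd and positive real, $y_1=T+\sum\beta_\nu^2/\La_\nu$. With $h=g^\chi/y^\chi$, the share is $\mathbf y_0[V]+y^\chi(w+h\cdot V)^2$. This is equivalent to
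\[
(w-v)^2/Z+\mathbf y_0[V]+y_1(v+h\cdot V)^2 .
\]
Away from $0$ and $\infty$, both $\mathbf y_0$ and $h$ have poles only at the zeros of $y^\chi$. The coefficients
\[
y_1h=\frac{g^\chi}{1-Zy^\chi},\qquad \mathbf y_0+y_1hh^T=\mathbf y^\chi+\frac{Zg^\chi(g^\chi)^T}{1-Zy^\chi}
\]
are regular at these zeros. The two fractions vanish to order greater than $M$ at $0$ and $\infty$. This gives \eqref{ext} with $a'_\nu=\beta_\nu h(i\nu)$, and (ii). By Lemma~\ref{share}, $h=\varphi(1+W_*/y^\chi)$, and $1/y^\chi=Z$ at the poles $i\nu$ of $y_1$. This is (iii).

Put $\mu_j=\frac2\pi\int_0^\infty\omega^{2j}\chi\,d\omega$, $d_j=\mu_{j-1}\mu_{j+1}-\mu_j^2$ and $\Delta=\det(\mu_{p+q})_{p,q=-1}^1$. Expanding at $0$ and $\infty$, and using $d_1d_{-1}-d_0^2=\mu_0\Delta$, we find
\[
\lim_{s\to\infty}\frac Zs=\frac1{\mu_0},\qquad \lim_{s\to\infty}\frac Ts=\frac{\mu_0^2\mu_{-1}}{d_0},\qquad \sum\beta_\nu^2\nu=\frac{\mu_0^2\mu_{-1}^2\Delta}{d_0^2d_{-1}} .
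\]
Normalize $k'=1$, and write the determinants as integrals of squared Vandermonde determinants. For a narrow band we get $\mu_j\asymp M^{-1}$, $d_j\asymp M^{-4}$ and $\Delta\asymp M^{-9}$. For a wide band we get $\mu_0\asymp1$, $\mu_{-1}\asymp d_0\asymp k^{-1}$, $d_{-1}\asymp k^{-3}$ and $\Delta\ls k^{-3}$. Together with the symmetry $\chi(kk'/\omega)=\chi(\omega)$, this proves (i).
\end{proof}

\section{Reduction to a chain}\label{s4}
Formula \eqref{split} repeats the whole denominator in every summand, so we can afford it only with a bounded number of summands. We first distribute the degree among blocks. A \emph{chain} is an expression
\begin{equation}\label{chain}
\sum_{l=1}^mY_{\varphi_l}[u,V_{l-1},V_l]+s\,\mathcal C[V]+s^{-1}\mathcal L[V],\qquad V_0=V_m=0,
\end{equation}
together with points $k_0<\dots<k_m$ of $e^{\mathbb Z}$. The \emph{blocks} $\varphi_l=(\varphi_l^u,\varphi_l^-,\varphi_l^+)$ are factors, with $\varphi_1^-=\varphi_m^+=0$. The nodes $V_c$ are the \emph{links}. Let $J_l=[e^{-c_1}k_{l-1},e^{c_1}k_l]$, where $c_1\ge3$ is an absolute integer fixed below. The \emph{level} of the chain is defined by
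\begin{equation}\label{level}
\lambda(k)^2=\max_l\ \max_{h\in J_l\cap e^{\mathbb Z}}I_h(\varphi_l^u)\,e^{-\frac32d(k,h)} .
\end{equation}
Thus $\lambda(k)\le\lambda(k')e^{\frac34d(k,k')}$.

\begin{prop}\label{pchain}
Let $0<\ep<1$. Every positive real function of degree $n\ge1$ is obtained, by finitely many passages to a pointwise limit, from admittances of chains with the following properties:
\begin{enumerate}
\item[(a)] $m$ and the total degree of the denominators are $O_\ep(n)$;
\item[(b)] $\mathcal C$ and $\mathcal L$ are tridiagonal, $\mathcal C_{cc}\asymp1/k_c$, $\mathcal L_{cc}\asymp k_c$, and
\[
k_{c+1}|\mathcal C_{c,c+1}|+k_c^{-1}|\mathcal L_{c,c+1}|\le\ep(k_c/k_{c+1})^2;
\]
\item[(c)] $I(\varphi_l^-;\La_{k_{l-1}}^{41})\le\ep$ and $I(\varphi_l^+;\La_{k_l}^{41})\le\ep$;
\item[(d)] $I(\varphi_l^u;(k_{l-1}/\omega)^j)\ls\lambda(k_{l-1})^2$ and $I(\varphi_l^u;(\omega/k_l)^j)\ls\lambda(k_l)^2$ for $j=3,5$;
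\item[(e)] if $|s|\in[k_{l-1},k_l]$ lies outside $O_\ep(1)$ \emph{exceptional} windows, then $\varphi_l$ is holomorphic at $s$, and its components have comparable moduli at $s$ and $-s$.
\end{enumerate}
\end{prop}
\begin{proof}
We take an integer $K$ large in terms of $\ep$, and then an odd integer $M$ large in terms of $K$.

\textbf{Step 1. A pencil with one common node.} Replacing $s$ by $(s+\delta)/(1+\delta s)$, we may assume that $Y$ has no poles on the extended imaginary axis, and that $\operatorname{Re}Y=|N_0/Q_0|^2$ there, with $N_0,Q_0$ stable of degree $n$. Then $Y=\lim_{\delta\to0}Y_\varphi$, where
\[
\varphi=\frac{sN_0N_{0*}}{Q_0N_0(s+\delta)(1+\delta s)} .
\]
So let $Y=Y_\varphi$, with a denominator $Q$ of degree $2n+2$. Put
\[
\lambda_0(k)^2=\max_hI_h(\varphi)e^{-\frac32d(k,h)} .
\]
Take as cuts the ends of the windows which contain frequencies of \eqref{darl}, and two remote points $k_0,k_m$. For each of these cuts add the ends of a window at which the maximum defining $\lambda_0$ is attained. Then $m=O(n)$. Since $I_h(\varphi)=O_\varphi(e^{-2d(h,1)})$, the other cuts can be kept fixed as $k_0\to0$ and $k_m\to\infty$.

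Let $\chi_l=|\psi_l|^2$ be the band $[k_{l-1},k_l]$ of order $M$. By Lemma~\ref{share} we may replace $Y$ by the admittance of the sum of the shares and of $\sum Y_{\psi_l}w^2$. There are $O_M(n)$ frequencies $\nu$. Regard the weights $\chi_l(\nu)$ as nonnegative unknowns. Prescribe their sum over $l$ for each $\nu$, and prescribe for each $l$ the three moments in Lemma~\ref{share} for odd $|j|\le14K+1$. These are $O_M(n)$ linear equations. By Carath\'eodory's theorem there is a solution with $O_M(n)$ nonzero weights, and we use it in place of $\chi_l(\nu)$.

Replace $Y_{\psi_l}w^2$ by its Darlington pencil, with a new node $w_l$. As $M$ is odd, this pencil has $y_0=0$. Give each mode one coordinate, and multiply its coefficients by $\sqrt\nu$. The result is
\[
\sum w_l^2+s\ip{(s^2+\Theta)^{-1}(z+wb),z+wb},\qquad z=\sum(ua_l+w_lr_l),\quad b=\sum b_l .
\]
Here $\Theta=\operatorname{diag}(\nu^2)$ acts in $\bigoplus\mathcal H_l$, and $a_l,b_l,r_l\in\mathcal H_l$. For $|j|\le7K$ we have
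\begin{equation}\label{deep}
\begin{gathered}
\ip{\Theta^jb_l,a_l}=\ip{\Theta^jb_l,r_l}=\ip{\Theta^ja_l,r_l}=0,\\
\ip{\Theta^jb_l,b_l}=\frac4\pi\int_0^\infty\omega^{2j}\chi_l\,d\omega,\qquad
\ip{\Theta^ja_l,a_l}=I(\varphi;\omega^{2j+1}\chi_l).
\end{gathered}
\end{equation}
Let $H$ be the compression of $\Theta$ to $\mathcal H=b^\perp$. Minimization over $w$ turns the second term of the pencil into
\begin{equation}\label{var}
s\ip{(s^2+H)^{-1}z,z}=\min_{x\in\mathcal H}\{s^{-1}\|x-z\|^2+s\ip{H^{-1}x,x}\}.
\end{equation}

\textbf{Step 2. Separating vectors.} For $0<c<m$ let $F_c^-$ and $F_c^+$ consist of the vectors of $\mathcal H$ supported in $l\le c$ and in $l>c$ respectively. They are orthogonal, also for the form of $H$. Put
\[
G_c^-=H^{-K}F_c^-,\qquad G_c^+=H^{K+1}F_c^+ .
\]
These spaces are orthogonal for both forms in \eqref{var}, and their sum has codimension one. Let $\xi_c\in\mathcal H$ be a unit vector orthogonal to this sum. We claim that
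\begin{equation}\label{conc}
\|(H/k_c^2)^{\pm K}\xi_c\|\ls K^4 .
\end{equation}

First we pass to a model. Replace $\mathcal H_l$ by the span $\mathcal S_l$ of $\omega^{2j}$, $|j|\le3K$, in $L^2(\frac4\pi\chi_l\,d\omega)$. Replace $b_l$ by $1$, and $\Theta$ by the compression of $\omega^2$. Write $b=b_-+b_+$ according to the cut. In both systems $Hx=\Theta x-\gamma b$ and $H^{-1}x=\Theta^{-1}(x-\gamma'b)$, where $\gamma,\gamma'$ are determined by orthogonality to $b$.

The vector $\xi_c$ is characterized, up to a scalar, by two conditions: the left part of $H^{-K}\xi_c$ is a multiple of $b_-$, and the right part of $H^{K+1}\xi_c$ is a multiple of $b_+$. Hence the two parts of $H^j\xi_c$, $|j|\le K+1$, are obtained from $b_\pm$ by Laurent polynomials in $\Theta$ of degree at most $2K+2$. By \eqref{deep} such vectors have the same inner products in both systems. So it suffices to prove \eqref{conc} in the model.

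A polynomial $q$ satisfies $\max_Jq^2\le(\deg q+1)^2|J|^{-1}\int_Jq^2$ on any interval $J$ of Euclidean length $|J|$, by its Legendre expansion. We apply this with $|J|\asymp\omega/K$. For unit vectors $p\in\mathcal S_l$ it gives
\begin{equation}\label{nik}
p(\omega)^2\ls K^3/\omega,\qquad k_{l-1}\le\omega\le k_l .
\end{equation}
Thus only $O(1/K)$ of the mass of $p^2$ lies in $[k_{l-1},k_l]$ within distance $K^{-4}$ of its ends. The mass outside this interval, even with the weight $1+\omega^2/k_l^2$, is $O_K(1/M)$, by equivalence of norms on the end windows. So the spectrum of $\Theta$ on $\mathcal S_l$ lies in $[k_{l-1}^2(1+K^{-4}),k_l^2(1-K^{-4})]$.

Normalize $k_c=1$, and let $\theta_-<1<\theta_+$ be the nearest eigenvalues of $\Theta$. Testing with $\omega^{\pm2K}$ gives $\theta_\pm=1+O(1/K)$. A unit eigenvector $p$ with eigenvalue $\theta$ satisfies $p(\sqrt\theta)\ip{p,b}=1$. So \eqref{nik} shows that $b$ has spectral mass $\gtrsim K^{-3}$ at each of $\theta_\pm$.

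The eigenvalues of $H$ are the zeros of $\ip{(\Theta-\theta)^{-1}b,b}$, and they interlace with those of $\Theta$. Let $\theta_0$ be the one in $(\theta_-,\theta_+)$. If $\theta_0\le1$, then
\[
\frac{K^{-3}}{\theta_0-\theta_-}\ls\ip{(\Theta-\theta_0)^{-1}b_+,b_+}\ls K^4\ip{\Theta^{-1}b_+,b_+}\ls K^4 .
\]
If $\theta_0\ge1$, we argue likewise with $\|b_-\|\ls1$. In both cases $|\theta_0-\theta_\pm|\gtrsim K^{-7}$.

Write $x=x_1+x_2$, where $x_1$ lies in the spectral subspace of $H$ below $\theta_-$. For $x\in F_c^-$ we have $\ip{Hx,x}\le\theta_-\|x\|^2$, whence $\|x_2\|\ls K^4\|x_1\|$. By interlacing, this spectral subspace has the dimension of $F_c^-$, so every $x_1$ occurs. As $H^{-K}\xi_c\perp F_c^-$, we get
\[
\|(H^{-K}\xi_c)_1\|\ls K^4\|(H^{-K}\xi_c)_2\|\le K^4\theta_0^{-K}\ls K^4 .
\]
Now let $x_1$ be the spectral component above $\theta_+$. For $x\in F_c^+$ we have $\|x_2\|\ls K^4\|H^{1/2}x_1\|$. In the same way $\|(H^{K+1/2}\xi_c)_1\|\ls K^4\theta_0^{K+1}\ls K^4$. This proves \eqref{conc}.

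\textbf{Step 3. The links.} We return to the original system; $o(1)$ refers to $K\to\infty$. By \eqref{conc}, $(H/k_c^2)^j\xi_c=\xi_c+o(1)$ for each fixed $j$. For $j=0,1$ let $\mathsf G_j$ be the matrix with entries $\ip{H^j\xi_c,\xi_{c'}}$. Splitting the spectrum at $k_ck_{c'}$, we see that its off-diagonal entries are at most $(k_ck_{c'})^je^{-Kd(k_c,k_{c'})/2}$ in modulus. The Neumann series gives
\begin{equation}\label{gram}
(k_ck_{c'})^j(\mathsf G_j^{-1})_{cc'}=\delta_{cc'}+o(1)e^{-Kd(k_c,k_{c'})/3}.
\end{equation}

Let $\mathcal B$ be the orthogonal complement of all $\xi_c$ in $\mathcal H$. Put $\mathcal B_l=G_{l-1}^+\cap G_l^-$, where $G_0^+=G_m^-=\mathcal H$. The spaces $G_c^-$ increase with $c$, and the spaces $G_c^+$ decrease. Decomposing a vector of $\mathcal B$ at each cut and taking differences, we obtain $\mathcal B=\bigoplus\mathcal B_l$. This sum is orthogonal for both forms.

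The vectors $f_c=\sum_{c'}(\mathsf G_0^{-1})_{cc'}\xi_{c'}$ and $f_c'=\sum_{c'}(\mathsf G_1^{-1})_{cc'}H\xi_{c'}$ minimize the two forms under the conditions $\ip{f,\xi_{c'}}=\delta_{cc'}$. Removing a component in $G_{c-1}^-$ or $G_{c+1}^+$ preserves these conditions. So both vectors lie in $G_{c-1}^+\cap G_{c+1}^-$. Consequently the matrices $\mathsf G_j^{-1}$ are tridiagonal, and $\rho_c=f_c-f_c'$ lies in $\mathcal B_c\oplus\mathcal B_{c+1}$. By \eqref{gram},
\begin{equation}\label{rho}
\|H^j\rho_c\|=o(1)k_c^{2j},\qquad |j|\le40 .
\end{equation}

Let $\mathcal D_l$ consist of the vectors of $\mathcal H_l$ orthogonal to $\Theta^jb_l$ for $|j|\le K+1$. Then $\mathcal D_l\subset\mathcal B_l$, and $H^{-1}=\Theta^{-1}$ on $\mathcal D_l$. By \eqref{deep}, $\Theta^ja_l$ and $\Theta^jr_l$ lie in $\mathcal D_l$ for $|j|\le40$. Substitute $x=x_0+\sum V_cf_c'$, with $x_0\in\mathcal B$, in \eqref{var}, and minimize over $x_0$. We get
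\[
s\ip{(s^2+H_0)^{-1}z',z'}+s\,\mathsf G_1^{-1}[V]+s^{-1}\mathsf G_0^{-1}[V],\qquad z'=z+\sum V_c\rho_c,
\]
where $H_0^{-1}$ is the compression of $H^{-1}$ to $\mathcal B$. The operator $H_0$ preserves each $\mathcal B_l$.

For $x\in\mathcal B_l$ we have $H^{-1}x-H_0^{-1}x=\sum_{c=l-1,l}\ip{H^{-1}x,\rho_c}\xi_c$. By \eqref{rho} this gives $\|H^jH_0^{-1}x\|\asymp\|H^{j-1}x\|$ for $|j|\le40$. The same is true on $\mathcal B_c\oplus\mathcal B_{c+1}$, where the sum has three terms. Iterating, we see that \eqref{rho} holds with $H_0$ for $|j|\le30$. For these $j$ we also have $H_0^ja_l=\Theta^ja_l$, and $H_0^jr_l=H^jr_l$ is orthogonal to $a_l$ and to every $\rho_c$.

Perturb $H_0|\mathcal B_l$ and $r_l$ slightly, so that $r_l$ becomes cyclic. Project $a_l$ and the components of the $\rho_c$ to restore the last orthogonality relations. The change is arbitrarily small, since the vectors $H_0^jr_l$, $|j|\le30$, are linearly independent. Each $\mathcal B_l$, together with $w_l^2$, is now a Darlington pencil. After the substitution $V_c\mapsto\sqrt{k_c}\,V_c$ we have a chain with (a) and (b). Formula \eqref{mom} with $\chi=1$ gives (c). It also gives
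\[
I(\varphi_l^u;\omega^j)\asymp I(\varphi;\omega^j\chi_l)\qquad\text{for odd }|j|\le5 .
\]

\textbf{Step 4. Properties (d) and (e).} The last relation gives (d) with $\lambda_0$ in place of $\lambda$. Let $[k_{l-1},k_l]$ be one of the maximizing windows of Step~1. Its mass is $\lambda_0(k_{l-1})^2$, by the triangle inequality. Hence $I(\varphi_l^u;\omega/k_l)\gtrsim\lambda_0(k_l)^2$ and $I(\varphi_l^u;\La_{k_l}^3)\ls\lambda_0(k_l)^2$. So some window within an absolute distance $c_1$ has $I_h(\varphi_l^u)\gtrsim\lambda_0(k_l)^2$. Thus $\lambda_0\ls\lambda$ at all cuts, and (d) follows.

For (e) we may assume $k_l>ek_{l-1}$. On $(k_{l-1},k_l)$ the argument of $Q(i\omega)$ increases by at most $\pi$, and that of $F(i\omega)$ by $O(M)$. So $\mathcal H_l$ has $O(M)$ frequencies there. Since $\mathcal B_l\subset G_l^-\ominus G_{l-1}^-$ (with $G_0^-=0$), we have $\dim\mathcal B_l\le\dim\mathcal H_l$. Thus $\mathcal D_l$ has codimension $O(K)$ in both spaces. By the min-max principle, the block $l$ also has $O(M)$ frequencies in this interval, apart from its end windows.

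At distance more than $2$ from these frequencies and from the ends, the function $y$ of the block equals $Cs(1+\vartheta_1)+\Gamma s^{-1}(1+\vartheta_2)$ with $|\vartheta_j|<1/10$. Here $C$ and $\Gamma$ are constant between consecutive frequencies. Outside $O(M)$ further windows, one of $1$, $C|s|$, $\Gamma/|s|$ is ten times larger than the other two. There $|1+y|\asymp|1-y|\ne0$, and (e) follows from $\varphi_l=g/(1+y)$, since $g$ and $y$ are odd.
\end{proof}

\section{Marks and pieces}\label{s5}
Fix such a chain, and substitute $V_c\mapsto\lambda(k_c)V_c$. The bounds in (c) become $\ep\lambda(k_c)^2$. For small $\ep$, property (b) shows that the last two terms of \eqref{chain} form a signed network of size $O(m)$ plus tanks
\begin{equation}\label{ltank}
c'\lambda(k_c)^2\La_{k_c}(s)V_c^2
\end{equation}
with an absolute $c'>0$. By \eqref{level}, (c) and (d), we have $I_h(\varphi_l)\ls\lambda(h)^2$ for all $h$.

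\subsection{}
Mark the points of $J_l\cap e^{\mathbb Z}$ which lie within distance $c_1$ of $k_{l-1}$, of $k_l$, or of an exceptional window. For each such point $k$, mark also a point $h\in J_l$ which maximizes $I_h(\varphi_l^u)e^{-\frac32d(k,h)}$. These are the $O_\ep(1)$ \emph{marks} of the block $l$.

A maximizer is its own maximizer. A point outside $J_l$ has the same maximizer as the nearer end of $J_l$. A mark of another block which lies in $J_l$ is a mark of the block $l$. Therefore each mark $h$ has a \emph{donor}, i.e., a mark $h'$ of some block $l'$ such that
\begin{equation}\label{donor}
\lambda(h)^2=\lambda(h')^2e^{-\frac32d(h,h')},\qquad \lambda(h')^2=I_{h'}(\varphi_{l'}^u).
\end{equation}

If $a_0/e$ and $b_0$ are consecutive marks of a block and $a_0<b_0$, we call $[a_0,b_0]$ a \emph{gap}. No donor lies inside a gap. Omit the index $l$, and let $c_0$ be the constant Laurent coefficient of $\varphi^u$ in the annulus $a_0\le|s|\le b_0$. Put
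\[
\mathcal M(\nu)=\max\{\lambda(a_0)a_0/\nu,\ |c_0|,\ \lambda(b_0)\nu/b_0\},\qquad\nu>0 .
\]

\begin{lem}\label{gap}
We have $|c_0|\ls\min(\lambda(a_0),\lambda(b_0))$, and in this annulus
\[
|\varphi^u(s)-c_0|\ls\lambda(a_0)a_0/|s|+\lambda(b_0)|s|/b_0,\qquad |\varphi^\pm(s)|\ls\sqrt\ep\,\mathcal M(|s|).
\]
For all $h$ we have $I_h(\varphi)\ls\mathcal M(h)^2$ and $I_h(\varphi^\pm)\ls\ep\mathcal M(h)^2$.
\end{lem}
\begin{proof}
In the right half-plane $|\varphi^u|$ is at most the Poisson integral of its boundary values. So its area mean over $\{k/4\le|s|\le4k,\ \operatorname{Re}s>0\}$ is $\ls\sum_he^{-d(k,h)}\lambda(h)\ls\lambda(k)$. By (e) and the mean value inequality, $|\varphi^u(s)|\ls\lambda(|s|)$ for $a_0/2\le|s|\le2b_0$. Cauchy's estimates give the pointwise claims on $\varphi^u$.

The same argument applies to $s\varphi^-$ and $\varphi^+/s$. Their window masses are at most $\ep\lambda(k_{l-1})^2k_{l-1}^2$ and $\ep\lambda(k_l)^2k_l^{-2}$. The remaining claims follow because $k\lambda(k)$ increases and $\lambda(k)/k$ decreases.
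\end{proof}

\subsection{}
Let $R$ be a large constant. We split each block by \eqref{split} into \emph{pieces} $\phi=\varphi\psi$, using bands of order $20$.

Each mark $h$ gives a \emph{short} piece with the band $[h,eh]$. The first of these bands is extended to $0$, and the last to $\infty$.

Divide a gap into the intervals $[a_0,a_1]$, $[a_1,b_1]$, $[b_1,b_0]$ on which the first, second and third term of $\mathcal M$ is the largest; some may be degenerate. An interval of length at most $10\log R$ gives one short piece. A longer interval $[a_0,a_1]$ gives a short piece on $[a_0,R^3a_0]$ and a \emph{ramp} on $[R^3a_0,a_1]$. A longer interval $[b_1,b_0]$ is treated symmetrically. If $[a_1,b_1]$ is longer, put $a'=Ra_1$ and $b'=b_1/R$, and multiply its band by each term of
\[
\frac{a'^2}{a'^2+\omega^2}+\frac{(b'^2-a'^2)\omega^2}{(a'^2+\omega^2)(b'^2+\omega^2)}+\frac{\omega^2}{b'^2+\omega^2}=1 .
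\]
The first product is divided into a short piece on $[a_1,R^3a_1]$ and a ramp on $[R^3a_1,b_1]$. The third is divided symmetrically. The second is a \emph{flat} piece.

Each piece has a \emph{centre} $k_*$, and a mark $h$ called its \emph{home}. For the piece of a mark both are that mark. A short piece in a gap is centred at one of its ends lying in $\{a_0,a_1,b_1,b_0\}$. A ramp is centred at the end where it was cut from a short piece. The home is $a_0/e$ for the centres $a_0,a_1,R^3a_0,R^3a_1$, and $b_0$ for the symmetric ones. A flat piece has both centres $a_1,b_1$ and both homes.

Ramps and flat pieces are called \emph{long}. For a long piece on $[a,b]$ put $Z_0(\nu)=a/\nu+\nu/b$. Lemma~\ref{gap}, properties (c) and (d), and the decay of the bands give the following.
\begin{itemize}
\item A short piece has an amplitude $A$ such that
\begin{equation}\label{short}
I(\phi;\La_{k_*}^5)\le A^2,\qquad I(\phi^\pm;\La_{k_*}^5)\le\ep A^2,\qquad A^2\La_{k_*}(h)\ls_R\lambda(h)^2 .
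\end{equation}
Here $A\asymp\lambda(h)$ for the piece of a mark, and $A\asymp_R\mathcal M(k_*)$ in a gap.
\item For a ramp with home $a_0/e$ put $A=R\lambda(a_0)a_0/k_*$, and symmetrically for the home $b_0$. Then $|\phi(s)|\ls A/\La_{k_*}(|s|)$ for $2a\le|s|\le b/2$, and
\begin{equation}\label{ramp}
I(\phi;\La_{k_*}^2Z_0)\ls A^2,\qquad A^2\La_{k_*}(h)\ls\lambda(h)^2/R .
\end{equation}
\item For a flat piece $\varphi^u(s)=c_0(1+O(Z_0(|s|)))$ on $a\le|s|\le b$, and
\begin{equation}\label{flat}
I(\phi;Z_0^3)\ls c_0^2/R^2,\qquad c_0^2\La_{k_*}(h)\ls\lambda(h)^2 .
\end{equation}
\end{itemize}

\section{Removal of the transformers}\label{s6}
\subsection{}
Let $M_1$ be a large integer. We apply Lemmas~\ref{share} and~\ref{extract} to each piece. For a short piece use the order $M_1$ and the cuts $k_*e^{j/M_1}$, $|j|\le M_1^2$. For a long piece use the order $20$ and the cuts $a,b$. Add the donor of each home as a cut, if it lies outside the range of these cuts and at distance at least $1$ from all other cuts. Finally add two remote cuts, which will tend to $0$ and $\infty$. Every band is narrow or wide, and at most five are wide.

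Substitute $w\mapsto tw$ and $v\mapsto tv$ for all nodes of the piece, with a weight $t>0$ chosen below. The piece becomes a signed network, plus a tank $t^2T(s)v^2$ for each band, plus modes
\begin{equation}\label{final}
(\alpha u+P)^2/\La_\nu(s),\qquad P=t\beta v+p^-V_{l-1}+p^+V_l .
\end{equation}
For a mode of the band $[k,k']$ put
\[
p=|p^-|+|p^+|,\qquad E=|\alpha|+p,\qquad D=1+(\nu/k')^2+(k/\nu)^2 .
\]
Let $f$ be an odd Laurent polynomial of degree at most $5$ with nonnegative coefficients. By Lemma~\ref{extract}, in each band
\begin{equation}\label{key}
\sum\beta^2T(\nu)\ls1,\qquad \sum E^2D^4f(\nu)\ls I(\phi;\chi D^4f).
\end{equation}
The second bound also holds for each component. The sum of $\chi D^4$ over the bands of a piece is $O(1)$.

A mode of a long piece is \emph{inner} if it belongs to the band $[a,b]$ and $c_2a\le\nu\le b/c_2$, where $c_2$ is a large absolute constant. All other modes of the piece satisfy $1/T(\nu)\ls Z_0(\nu)$. An inner mode of a flat piece is called a \emph{tie}. The other modes of a flat piece receive the left centre and home if their band lies below $a$, or if their band is $[a,b]$ and $\nu<c_2a$. Otherwise they receive the right ones.

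\begin{lem}\label{est}
Given $\eta>0$, one can choose $R$, then $M_1$, then $\ep$, depending only on $\eta$, and the weights $t$, so that the following hold.
\begin{enumerate}
\item[(i)] For each band, $S_1=\sum|\beta|ED/T(\nu)\le\eta t$, ties being excluded.
\item[(ii)] For the modes of a piece with home $h$, $S_2=\sum|\alpha|\,\|P\|D\La_h(\nu)\le\eta\lambda(h)^2$, ties being excluded.
\item[(iii)] A flat piece has at most one tie. For it $|\alpha|=\|P\|$ and $|\beta|p\,b/\nu\le\eta t$.
\item[(iv)] The sum of $|p^-|(t|\beta|+E)D\La_{k_{l-1}}(\nu)$ over all modes of the block $l$ is at most $\eta\lambda(k_{l-1})^2$, and symmetrically for $p^+$.
\item[(v)] The narrow bands of the piece of a donor $h'$ contain modes, called \emph{anchors}, with $\nu\asymp h'$, $\|P\|\le|\alpha|/4$ and $\sum\alpha^2\gtrsim\lambda(h')^2$.
\end{enumerate}
\end{lem}
\begin{proof}
We use \eqref{key} with the Cauchy--Schwarz inequality, and the bound $\La_h(\nu)\le\La_{k_*}(h)\La_{k_*}(\nu)$.

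\textbf{Ramps.} Take $t=R^{1/2}A$, and let, say, $k_*=b$. Let $\Psi=\phi\,(F_*/F)(1+ZW_*)$ be the function in Lemma~\ref{extract}(iii) for the band $[a,b]$. The function $b\Psi(s)/s$ is $O(A)$ for $2a\le|s|\le b/2$. So its odd part is $O(AZ_0(|s|))$ for $c_2a\le|s|\le b/c_2$. At a mode $\Psi(i\nu)$ is real, so this function equals its odd part there. Hence $E\La_{k_*}(\nu)\ls A|\beta|T(\nu)$ for inner modes. Using \eqref{ramp} for the other modes, we get
\[
\sum|\beta|ED\La_{k_*}\ls A+\Big(\sum E^2D^2\La_{k_*}^2Z_0\Big)^{1/2}\ls A .
\]
Each band lies on one side of $k_*$, so $1/T\ls\La_{k_*}$ and $S_1\ls R^{-1/2}t$. Since $\La_{k_*}Z_0\ge1$, we also have $\sum E^2D\La_{k_*}\ls A^2$. Thus $S_2\ls tA\La_{k_*}(h)\ls R^{-1/2}\lambda(h)^2$.

\textbf{Flat pieces.} Here
\[
\Psi^u(s)=\frac{c\,b's}{(s+a')(s+b')}\big(1+O(Z_0(|s|))\big),
\]
with real $c$ and $|c|\asymp|c_0|$. For $c_2a\le\nu\le b/c_2$ the argument of $\Psi^u(i\nu)/c$ is
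\[
\arctan(Ra/\nu)-\arctan(R\nu/b)+O(Z_0(\nu)).
\]
The derivative of the error in $\log\nu$ is also $O(Z_0)$. For large $c_2$ and $R$ this argument has modulus less than $\pi$. It can vanish only for $\sqrt{ab}/2\le\nu\le2\sqrt{ab}$, where it strictly decreases. So there is at most one tie.

If there is none, take $t=|c_0|$. Otherwise $|\alpha/\beta|\asymp|c_0|$, and $p/|\beta|\ls\sqrt\ep|c_0|$ by Lemma~\ref{gap}. So the equation $|\alpha|=t|\beta|+p$ defines $t\asymp|c_0|$. By \eqref{key}, $|\beta|\ls(b/a)^{1/4}$ and $|p^-|^2(\nu/k_{l-1})^5\ls\ep\lambda(k_{l-1})^2$. Also $k_{l-1}\lambda(k_{l-1})\le|c_0|a$. With the symmetric bounds for $p^+$ this gives $p\ls\sqrt\ep|c_0|(a/b)^{5/4}$, and (iii) follows.

The other modes satisfy $\La_{k_*}\ls DZ_0$. By \eqref{flat},
\[
S_1\ls\frac{|c_0|}R,\qquad \sum|\beta|ED\La_{k_*}\ls\frac{|c_0|}R,\qquad \sum E^2D\La_{k_*}\ls\frac{c_0^2}{R^2}.
\]
Thus $S_1\ls t/R$ and $S_2\ls\lambda(h)^2/R$. We now fix $R$.

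\textbf{Short pieces.} Take $t=M_1^{-1/2}A$. In a narrow band $[k,k']$ we have $T\asymp M_1\La_k$, so $S_1\ls M_1^{-3/2}A$. Also $\sum\beta^2/\La_{k_*}(\nu)\ls1/(M_1\La_{k_*}(k))$. Summing over the narrow bands, we get
\begin{equation}\label{narrow}
\sum\beta^2/\La_{k_*}\ls1,\qquad\text{and hence}\qquad\sum|\beta|ED\La_{k_*}\ls A .
\end{equation}
In a wide band $1/T\ls\La_{k_*}$ and $\chi D^4\ls e^{-2M_1}\La_{k_*}^2$. So there $S_1\ls\sum|\beta|ED\La_{k_*}\ls e^{-M_1}A$. Finally, $\sum|\alpha|pD\La_{k_*}\ls\sqrt\ep A^2$ by \eqref{short}. Thus
\[
S_1\ls t/M_1,\qquad S_2\ls_R(M_1^{-1/2}+\sqrt\ep)\lambda(h)^2 .
\]

For the piece of a donor, \eqref{donor} and Lemma~\ref{extract}(ii) give $\sum\alpha^2\nu/h'\gtrsim\lambda(h')^2$ and $\sum\alpha^2\La_{h'}^3\ls\lambda(h')^2$, the sums being over its narrow bands. So the modes with $\nu\asymp h'$ have $\sum\alpha^2\gtrsim\lambda(h')^2$. By \eqref{short} and \eqref{narrow} they have $\sum\|P\|^2\ls(M_1^{-1}+\ep)\lambda(h')^2$. Discarding those with $|\alpha|<4\|P\|$, we obtain (v). We now fix $M_1$.

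\textbf{Links.} Put $k=k_{l-1}$. Let $d$ be the distance from $k$ to the interval of a piece, or to its window if the band was extended. Then $t\ls_R\lambda(k)e^{6d}$. This is immediate from the definitions, except for the ramp in $[b_1,b_0]$. For that ramp use $d(a_0,b_1)\ge d(a_0,b_0)/8$, which follows from $\lambda(b_0)\le\lambda(a_0)(b_0/a_0)^{3/4}$.

In every band of the piece $1/T\ls_Re^d\La_k$. By (c), (d) and \eqref{key},
\[
\sum|p^-|^2D^2\La_k^5\ls\ep\lambda(k)^2e^{-36d},\qquad \sum E^2\La_k^{-3}\le\sum E^2(k/\nu)^3\ls\lambda(k)^2 .
\]
So the piece contributes $O_{R,M_1}(\sqrt\ep\,\lambda(k)^2e^{-d})$ to the sum in (iv). There are $O(j+1)$ pieces with $d\le j$, with a constant independent of $\ep$. Hence (iv) holds for small $\ep$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eta$ be a small absolute constant, and apply Lemma~\ref{est}. All parameters are now absolute. Each block has a bounded number of pieces and bands, and each band has a number of modes bounded by the degree of the block plus a constant. So there are $O(n)$ modes \eqref{final}, and the rest of the pencil is a signed network of size $O(n)$. We show that the tanks $t^2Tv^2$ and \eqref{ltank} pay for all modes.

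Consider a mode of the band $[k,k']$ with $|\alpha|<\|P\|$. It is neither a tie nor an anchor. Let $h$ be its home and $h'$ the donor of $h$. By the choice of the cuts, the anchors of $h'$ have frequencies $\nu_0\gtrsim k'$, or else $\nu_0\ls k$. We use Lemma~\ref{tail} in the first case and its reciprocal form in the second. In both cases the factor $1+\varrho^2$ is $O(D)$, so \eqref{demand} demands an amount
\[
\alpha_0^2\asymp|\alpha|\,\|P\|D\La_h(\nu)e^{d(h,h')} .
\]
Each point of $e^{\mathbb Z}$ is the home of $O(1)$ pieces, with a constant independent of $\eta$. By (ii) and \eqref{donor}, the total demand on $h'$ is
\[
\ls\eta\lambda(h')^2\sum_he^{-d(h,h')/2}\ls\eta\lambda(h')^2 .
\]
By (v) the anchors cover it.

A mode may be divided into proportional parts, and demands and costs are divided in the same proportion. List the demanding modes and the anchors of $h'$, and match them in order, dividing whichever is not yet exhausted. Each pair exhausts a mode, so $O(n)$ pairs arise in all. Apply Lemma~\ref{tail} to the pairs. Apply Lemma~\ref{direct} to all remaining modes and to the unused parts of the anchors. For a tie choose the capacitive cost. Otherwise choose the option whose main cost is capacitive if $\nu^2\ge kk'$, and inductive if $\nu^2<kk'$.

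At the node $v$ we have $q=t|\beta|E$ in Lemma~\ref{tail}, and the cost in Lemma~\ref{direct} has a coefficient at most $q$. So the main cost of a mode takes a fraction $O(|\beta|ED/(tT(\nu)))$ of one element of the tank $t^2T$. The secondary cost $2q\varrho^2s/\nu$ obeys the same bound, since it occurs only for $\nu^2<kk'\ls\nu_0^2$; its reciprocal form is symmetric. So does the cost charged to an anchor, since $D\asymp\La_k^2$ in a narrow band. A tie costs $2t|\beta|ps/\nu$ at $v$. By (i) and (iii), only a fraction $O(\eta)$ of each tank $t^2T$ is spent. By (iv), only a fraction $O(\eta)$ of each tank \eqref{ltank} is spent.

For small $\eta$ the pencil is therefore equivalent to a signed network of size $O(n)$. This bound is uniform in all the limits taken above, and Lemma~\ref{closed} gives $Y\in\mathcal N_{Cn}$.
\end{proof}

\section{Conclusion and open problems}\label{s7}
We have shown that $\mathcal E(n)$ has the exact order $n$. Thus transformers save at most a constant factor in the synthesis of two-terminal networks. Since $1/Y$ is positive real together with $Y$, the same holds for impedances. By the analogy of \cite{Sm}, it holds for mechanical networks of springs, dampers and inerters. In the language of \cite{Bes,KV} the result reads as follows.

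\begin{thm}
For a real rational function $Y$ of degree $n\ge1$ the following are equivalent:
\begin{enumerate}
\item[(i)] $Y$ is positive real;
\item[(ii)] $Y(s)=f(1,s,1/s)$, where $f$ is a Schur complement of a pencil $z_1A_1+z_2A_2+z_3A_3$ with positive semidefinite coefficients;
\item[(iii)] the same holds with $A_1,A_2,A_3$ the grounded Laplacians of weighted graphs having at most $Cn$ edges in all.
\end{enumerate}
\end{thm}
Here (i)$\Rightarrow$(iii) is Theorem~\ref{main}, and (iii)$\Rightarrow$(ii)$\Rightarrow$(i) is immediate.

The constant given by our proof is very large, so the classical networks remain smaller in low degrees. We do not determine a minimal network for an individual function.

\begin{prob}
Does $\mathcal E(n)/n$ converge, and what is the value of $\limsup\mathcal E(n)/n$?
\end{prob}

The double cover in Lemma~\ref{closed} produces graphs which in general are not planar.

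\begin{prob}
Does a linear bound hold for planar RLC networks?
\end{prob}

\end{document}
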